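# Distortion estimates for coordinates and triangulations under a lower curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in a complete Riemannian $n$-manifold with sectional curvature at least $-1$, a ball of definite size carries coordinates whose bi-Lipschitz distortion is bounded in terms of $n$ and a lower bound for the volume of the unit ball. No upper curvature bound and no injectivity radius enter. It follows that Gromov–Hausdorff close manifolds of this kind are uniformly bi-Lipschitz homeomorphic. This establishes the Lipschitz stability theorem announced by Perelman for Riemannian manifolds and their noncollapsed limits, in every dimension. If the diameter is bounded as well, we obtain triangulations of uniformly bounded distortion at every mesh size, and two-sided bounds for all positive eigenvalues of the Hodge Laplacian.

**Contents.** 1. Introduction · 2. Gluing maps of bounded distortion · 3. Coordinates from a limit cone · 4. Estimates · 5. Appendix

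## 1. Introduction

A computation on a Riemannian manifold usually starts from a flat model, either a chart or a triangulation. The distortion of the model decides what can be carried back to the manifold. Von Deylen, Glickenstein and Wardetzky [DGW16] show that barycentric coordinates on a well-shaped simplex of diameter $h$ distort the metric by $O(h^2)$. Their estimate applies once $h$ is small in terms of two-sided curvature bounds and the injectivity radius, and they mention length spaces as an unexplored direction.

A cone with a rounded tip shows what such hypotheses leave out. As the rounding shrinks, so does the admissible mesh size, although the surfaces remain uniformly bi-Lipschitz to the plane. We prove that this behaviour is general: lower bounds on curvature and volume already give flat models of bounded distortion.

### 1.1 Charts of bounded distortion

Riemannian manifolds are complete, connected, without boundary, and of dimension $n\ge2$. Let $\mathcal M(n,v)$ be the class of those with $\sec\ge-1$ in which every unit ball has volume at least $v>0$. Let $\overline{\mathcal M}(n,v)$ be the class of their pointed Gromov–Hausdorff limits. These limits are Alexandrov spaces, and their singular points may be dense.

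We write $B(p,r)$ for an open metric ball, $\lambda B$ for the concentric ball with $\lambda$ times the radius, and $\mathbb B(z,r)$ for a Euclidean ball in $\mathbb R^n$. Subsets carry the ambient distance.

**Definition 1.1.** A map is *$L$-bi-Lipschitz* if it multiplies all distances by factors in $[1/L,L]$. An *$L$-embedding* is an injective open map that is $L$-bi-Lipschitz near each point. An *$L$-chart* is an open $L$-bi-Lipschitz map into $\mathbb R^n$.

### 1.2 Main results

**Theorem 1.2 (coordinates).** There is $L=L(n,v)$ such that if $M^n$ has $\sec\ge-1$ and $\operatorname{vol}B(p,1)\ge v$, then $B(p,1/L)$ has an $L$-chart.

The volume bound is necessary, since such a chart forces one. Rounded cones show that the distortion cannot be made close to $1$ on balls of a uniform size. A lower Ricci bound does not suffice: the rescaled Eguchi–Hanson metrics contain arbitrarily small $2$-spheres of self-intersection $-2$.

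An *$\varepsilon$-isometry* is a map with $\varepsilon$-dense image that changes distances by at most $\varepsilon$.

**Theorem 1.3 (stability).** There is $L=L(n,v)$, and for each $\sigma>0$ there is $\varepsilon=\varepsilon(n,v,\sigma)>0$, such that every $\varepsilon$-isometry between spaces in $\overline{\mathcal M}(n,v)$ is within distance $\sigma$ of an $L$-bi-Lipschitz homeomorphism.

**Theorem 1.4 (triangulations).** Fix $n,v,D$, and let $X\in\overline{\mathcal M}(n,v)$ have diameter at most $D$.

(a) $X$ is $L(n,v)$-bi-Lipschitz homeomorphic to a member of a finite list of closed Riemannian manifolds. The list depends only on $n,v,D$.

(b) There is $\Lambda=\Lambda(n,v,D)$ such that for every $h\in(0,1]$ there are a piecewise flat manifold $(K,g^e)$, made of equilateral simplices with edge length $h$, and a $\Lambda$-bi-Lipschitz homeomorphism $x:K\to X$.

For a manifold $X=(M,g)$, part (b) gives $\Lambda^{-2}g^e\le x^*g\le\Lambda^2g^e$ almost everywhere. Theorem 1.2 also has a scale-invariant form.

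**Corollary 1.5.** If $M^n$ has $\sec\ge0$ and $\operatorname{vol}B(p,r)\ge vr^n$ for all $r$, then $M$ is $L(n,v)$-bi-Lipschitz homeomorphic to $\mathbb R^n$.

These statements are proved in Section 4.3. The constants come from compactness arguments and are not explicit. We do not treat Alexandrov spaces that are not noncollapsed limits of manifolds.

### 1.3 An application: The Hodge Laplacian

One of the uses of flat models proposed in [DGW16] is the Hodge decomposition. Its stability is governed by the first positive eigenvalue of the Laplacian on forms.

**Corollary 1.6.** There is $C=C(n,v,D)$ such that for every $M\in\mathcal M(n,v)$ of diameter at most $D$, the $j$-th positive eigenvalue of the Hodge Laplacian on $q$-forms satisfies
$$C^{-1}j^{2/n}\le\lambda_{q,j}(M)\le Cj^{2/n}\qquad(0\le q\le n,\ j\ge1).$$

*Proof.* We follow Dodziuk [Dod82]. The positive spectrum on $q$-forms is the union of the spectra on exact forms of degrees $q$ and $q+1$. The $j$-th eigenvalue on exact forms is
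$$\inf_V\ \sup\big\{\|\omega\|_{L^2}^2/\|\eta\|_{L^2}^2:\ 0\ne\omega\in V,\ d\eta=\omega\big\},$$
where $V$ ranges over $j$-dimensional spaces of exact $L^2$ forms. Pull-back by an $L$-bi-Lipschitz homeomorphism commutes with the weak exterior derivative and changes $L^2$ norms by a factor bounded in terms of $n$ and $L$. So the claim follows from Theorem 1.4(a) and Weyl's law on the finitely many models. ∎

Colbois and Courtois [CC90] proved a positive lower bound under two-sided curvature bounds. Upper bounds under a lower curvature bound are due to Lott [Lot18].

### 1.4 Related approaches

Triangulations of bounded distortion under two-sided curvature and injectivity radius bounds are studied in [DVW15, DGW16, Bow20]. For the reverse passage, from complexes to manifolds, see [Cat24].

Under a lower curvature bound, Grove, Petersen and Wu [GPW90] proved topological finiteness theorems. Perelman [Per91] showed that close Alexandrov spaces of the same dimension are homeomorphic. He also announced that the homeomorphisms can be chosen bi-Lipschitz, but that proof was never written down (see the introduction of [Kap07]). We know of no other proof, even for Riemannian manifolds. Bi-Lipschitz results are known when all singularities are almost Euclidean [BGP92], and for surfaces [BL03]. In general, Mitsuishi and Yamaguchi [MY19] obtain Lipschitz homotopy equivalences. Siebenmann and Sullivan [SS79] determined which polyhedra are Lipschitz manifolds.

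Our proof uses Perelman's topological theorem, Kapovitch's description of limit spaces [Kap02], and Sullivan's theory of Lipschitz homeomorphisms [Sul79]. The method of gluing maps on Whitney balls, with constants made uniform by compactness, is that of Tukia and Väisälä [TV81]. Induction on the volume ratio, with a stopping scale along the axis of a cone, is modelled on neck decompositions [CJN21, LN20]. The step that joins these tools is Proposition 3.9. It identifies all balls of nearly minimal volume ratio with one cone, consistently across locations and scales.

### 1.5 Structure of the paper

Section 2 concerns the gluing of bi-Lipschitz maps and involves no curvature. Section 3 studies manifolds close to a cone. Section 4 carries out the induction and proves the main results. The Appendix supplies one lemma in dimension four.

## 2. Gluing maps of bounded distortion

### 2.1 Sullivan's theorems

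A *modulus* is a nondecreasing function $\omega\ge0$ with $\omega(\delta)\to0$ as $\delta\to0$. The next two theorems are due to Sullivan [Sul79]. Detailed proofs, including the control of the bi-Lipschitz constant, are in [TV81, §§3–4].

**Theorem 2.1 (deformation).** Let $K\subset U\subset\mathbb R^n$, with $K$ compact and $U$ open. There are $\delta_0>0$, a modulus $\omega$ and a function $L\mapsto L^*$ with the following property. If $f:U\to\mathbb R^n$ is an $L$-embedding with $|f-\mathrm{id}|\le\delta\le\delta_0$, then there is an $L^*$-bi-Lipschitz homeomorphism $H$ of $\mathbb R^n$, compactly supported in $U$, with $H=f$ on $K$ and $|H-\mathrm{id}|\le\omega(\delta)$.

The usual formulation deforms $f$, continuously in $f$ and within a compact subset of $U$, to an embedding $f_1$ that is the identity on $K$. One then takes $H=f\circ f_1^{-1}$. The theorem holds in every dimension. It is essential for us that $\delta_0$ and $\omega$ do not depend on $L$.

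If $K\subset\mathbb B(0,R)$ and $U$ contains the $c$-neighbourhood of $K$, then all the data can be chosen to depend only on $n,R,c$. Indeed, replace $K$ by the union of the cubes of a fine grid that meet it, and $U$ by the $c/2$-neighbourhood of that union. Only finitely many pairs arise.

**Theorem 2.2 (approximation).** Let $m\ne4$. Every homeomorphism between metric $m$-manifolds that are locally bi-Lipschitz to open subsets of $\mathbb R^m$ is a uniform limit of locally bi-Lipschitz homeomorphisms.

### 2.2 Gluing on a cover by balls

**Lemma 2.3.** Let $X$ be proper and $Y$ geodesic, and let $\phi$ be an $L$-embedding of a neighbourhood of $\{d(u,\cdot)\le s\}\subset X$ into $Y$. A curve starting at $\phi(u)$ can leave $\phi(B(u,s))$ only through $\phi(\{d(u,\cdot)=s\})$. In particular,
$$\phi(B(u,s))\supset B(\phi(u),s/L).$$

*Proof.* The image of the open ball is open, and the image of the closed ball is compact. This gives the first claim. Up to its first exit, the curve lifts to a curve of length at least $s$, so it has length at least $s/L$. ∎

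**Lemma 2.4.** Given $n,N,L_0$, there are $\delta'>0$, a modulus $\omega'$ and a function $L\mapsto L'$ with the following property.

Let $B_a=B(z_a,r_a)$ be countably many balls in a proper geodesic space, such that each $20B_a$ has an $L_0$-chart. Let $\phi_a:20B_a\to Y$ be $L$-embeddings into a metric space. Call $a$ and $b$ *neighbours* if $3B_a\cap3B_b\ne\emptyset$. Suppose that each index has at most $N$ neighbours, itself included. Suppose also that, for some $\delta\le\delta'$, all neighbours satisfy
$$r_a\le2r_b,\qquad\phi_a(3B_a)\subset\phi_b(20B_b),\qquad d(\phi_b^{-1}\phi_a,\mathrm{id})\le\delta r_b\ \text{ on }3B_a.\tag{2.1}$$

Then there is a map $\Phi$ from $U=\bigcup B_a$ to $Y$ whose restriction to each $U\cap3B_a$ is an $L'$-embedding into $\phi_a(20B_a)$ with $d(\phi_a^{-1}\Phi,\mathrm{id})\le\omega'(\delta)r_a$.

*Proof.* Colour the indices with $1,\dots,N$ so that distinct neighbours have different colours. Let $U_j$ be the union of the balls $(2-j/N)B_a$ of colour at most $j$. Thus $U_0=\emptyset$ and $U_N=U$. We construct maps $\Phi_j$ on $U_j$ that satisfy the conclusion, with a constant $L_j$ and a modulus $\omega_j$ independent of $L$. At each of the $N$ steps we decrease $\delta'$ as needed.

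Suppose $\Phi_j$ is given. Let $V$ be the union of the balls $(2-(j+1)/N)B_b$ of colour at most $j$. For $a$ of colour $j+1$, let $K_a$ be the closure of $V\cap\frac52B_a$. The open $r_a/(2N)$-neighbourhood of $K_a$ lies in $U_j\cap3B_a$. On this neighbourhood $\phi_a^{-1}\Phi_j$ is an $LL_j$-embedding that moves points by at most $\omega_j(\delta)r_a$.

Apply Theorem 2.1 in the chart of $20B_a$, rescaled by $1/r_a$. By Lemma 2.3, the parameters $R$ and $c$ depend only on $N$ and $L_0$. We obtain a homeomorphism $H_a$ of $3B_a$ that equals $\phi_a^{-1}\Phi_j$ on $K_a$. Its local bi-Lipschitz constant is bounded in terms of $n,N,L_0,L$. It moves points by at most $\tilde\omega(\delta)r_a$, for a modulus $\tilde\omega$ independent of $L$. Define
$$\Phi_{j+1}=\Phi_j\ \text{ on }V,\qquad\Phi_{j+1}=\phi_aH_a\ \text{ on }U_{j+1}\cap\tfrac52B_a .$$
The definitions agree on overlaps, so $\Phi_{j+1}$ is open and locally bi-Lipschitz with a controlled constant. By (2.1), the displacement bound holds on every $U_{j+1}\cap3B_b$ with $\omega_{j+1}(\delta)=\omega_j(\delta)+2\tilde\omega(\delta)+\delta$.

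It remains to check injectivity on $U_{j+1}\cap3B_b$. Two points with the same image are at most $2\omega_{j+1}(\delta)r_b$ apart. If both lie in $V$, they coincide by induction. Otherwise one of them lies in $2B_a$ for a neighbour $a$ of $b$ of colour $j+1$. For $\omega_{j+1}(\delta)<1/8$, both then lie in $\frac52B_a$, where $\phi_aH_a$ is injective. ∎

### 2.3 From charts to stability

**Proposition 2.5.** Given $n$ and $L_0\ge1$ there is $L_1$, and for each $\sigma>0$ there is $\varepsilon>0$, with the following property. Let $X,Y$ be proper geodesic spaces and $K\subset X$. Let $\alpha$ map the $1$-neighbourhood of $K$ to $Y$, changing distances by at most $\varepsilon$. Suppose that $B(z,1/L_0)$ and $B(\alpha(z),1/L_0)$ have $L_0$-charts for all $z\in K$. Then some neighbourhood of $K$ has an $L_1$-embedding into $Y$ within distance $\sigma$ of $\alpha$.

*Proof.* Here $o(1)$ refers to $\varepsilon\to0$, with $n$ and $L_0$ fixed. Put $s=L_0^{-4}/4$ and $r=s/(20L_0)$.

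For $z\in K$, let $\chi,\chi'$ be the two charts, normalized to vanish at the centres. Their images contain $\mathbb B(0,L_0^{-2})$ by Lemma 2.3. On $\overline{\mathbb B}(0,s)$, the map $\chi'\alpha\chi^{-1}$ fixes $0$ and is $L_0^2$-bi-Lipschitz up to an additive error $L_0\varepsilon$. By the Arzelà–Ascoli argument it is within $o(1)$ of an $L_0^2$-bi-Lipschitz map $\beta$ fixing $0$. Hence
$$\phi_z=\chi'^{-1}\beta\chi:B(z,20r)\to Y$$
is $L_0^4$-bi-Lipschitz and within $o(1)$ of $\alpha$. It is open by invariance of domain.

Choose a maximal $r$-separated set $\{z_a\}$ in $K$, and put $B_a=B(z_a,r)$ and $\phi_a=\phi_{z_a}$. These balls cover $K$, and a volume count in a chart bounds the number of neighbours. For neighbours $a,b$ and $u\in3B_a$ we have $d(\phi_a(u),\phi_b(u))=o(1)$. Lemma 2.3, applied to $\phi_b$ on $B(u,r)$, gives (2.1) with $\delta=o(1)$.

Lemma 2.4 now yields a map $\Phi$ within $o(1)$ of $\alpha$. Two points with the same image are $o(1)$ apart. They therefore lie in a common ball $3B_a$ and coincide. ∎

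## 3. Coordinates from a limit cone

### 3.1 Noncollapsed limits

A *limit space* is a pointed limit of $n$-manifolds $(M_j,p_j)$ with $\sec\ge-1$ and $\inf_j\operatorname{vol}B(p_j,1)>0$. We write $\Sigma_x$ for the space of directions at $x$, and
$$\Theta(x,r)=\operatorname{vol}B(x,r)\big/\operatorname{vol}\mathbb B(0,r).$$

We use Gromov's compactness theorem, the Toponogov and Bishop–Gromov comparisons, and the basic theory of [BGP92]. In particular, volumes of balls converge, and $\Theta(x,0+)=\operatorname{vol}\Sigma_x/\operatorname{vol}S^{n-1}$. In nonnegative curvature, $\operatorname{vol}B(x,r)$ is a concave function of $r^n$. Tangent cones of limit spaces are limit spaces, by a diagonal argument.

We also need three deeper results. In the first two, $M_j\to X$ is a convergent sequence as above, and "converging to the identity" means uniformly close to the given Gromov–Hausdorff approximations.

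**Theorem 3.1 (Perelman [Per91]; see [Kap07, §7]).** For large $j$, any given ball of $X$ has open topological embeddings into $M_j$ that converge to the identity. Suppose moreover that $q_j\to q$ and that $d(q,\cdot)$ has no critical point on $\{d(q,\cdot)=1\}$. Then there are homeomorphisms $\{d(q,\cdot)=1\}\to\{d(q_j,\cdot)=1\}$ that converge to the identity.

**Theorem 3.2 (Kapovitch [Kap02]).**

(a) All iterated spaces of directions of $X$ are homeomorphic to spheres. In particular they have no boundary.

(b) Let $q_j\to q$. For some $r>0$ and all large $j$, there are strictly concave functions on $B(q_j,r)$ that converge uniformly to a continuous function with a strict maximum at $q$.

Part (b) is Perelman's construction of concave functions, in the form used in [Kap02]. We need it only in the Appendix.

**Theorem 3.3 (Li [Li15]).** Let $\Sigma',\Sigma$ be compact Alexandrov spaces of the same dimension and volume, where $\Sigma'$ has no boundary. Then every $1$-Lipschitz map of $\Sigma'$ onto $\Sigma$ is an isometry.

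### 3.2 Flat coordinates on a cone

Let $T$ be a limit space that is a nonnegatively curved metric cone. By the splitting theorem, $T=\mathbb R^k\times C$, where the cone $C$ contains no line. If $k<n$, the cross-section of $C$ is an iterated space of directions of $T$, so it is homeomorphic to $S^{n-k-1}$. We take the cone over such a homeomorphism and identify
$$T=\mathbb R^k\times\mathbb R^{n-k}=\mathbb R^n,\qquad S=\mathbb R^k\times\{0\}.$$

Thus $\mathbb R^n$ carries two metrics, the Euclidean one and $d_T$, with the same topology. Both are homogeneous under dilations and invariant under translations by $S$. Moreover $d_T(w,y)=|w-y|$ for $y\in S$. We assume no Lipschitz relation between them.

**Definition 3.4.** Let $Y$ be an $n$-manifold with $\sec\ge-1$. An *$\varepsilon$-approximation* is a map $\alpha:\overline{\mathbb B}(0,1/\varepsilon)\to Y$ that changes $d_T$-distances by at most $\varepsilon$, and whose image comes within $\varepsilon$ of every point of $B(\alpha(0),1/\varepsilon-1)$.

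**Lemma 3.5.** For each $\sigma>0$ and all sufficiently small $\varepsilon$, every $\varepsilon$-approximation is, on $\mathbb B(0,2)$, within $\sigma$ of a map that is an $L$-embedding for some $L<\infty$. Here the domain carries the Euclidean metric.

*Proof.* It suffices to treat a sequence of $\varepsilon_j$-approximations into manifolds $Y_j$, with $\varepsilon_j\to0$. Then $Y_j\to T$ without collapse. Theorem 3.1 gives open embeddings of $\mathbb B(0,3)$ that converge to the identity. If $n\ne4$, Theorem 2.2 makes them locally bi-Lipschitz, and we restrict them to $\mathbb B(0,2)$. The case $n=4$ is proved in the Appendix. ∎

The lemma gives no bound on $L$. A bound does hold wherever the target is already known to have uniform charts.

**Proposition 3.6.** For each $\sigma\in(0,1)$ there is $\varepsilon\in(0,\sigma/20)$, and then for each $L_0\ge1$ there is $L$, with the following property. Let $\alpha$ be an $\varepsilon$-approximation into $Y$, and let $|\zeta|\le1$. Suppose that $B(q,1/L_0)$ has an $L_0$-chart for every $q$ within $\sigma$ of $\alpha(\mathbb B(\zeta,1/8))$. Then there is an $L$-embedding $\mathbb B(\zeta,1/10)\to Y$ within $\sigma$ of $\alpha$.

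*Proof.* Take $\varepsilon$ from Lemma 3.5 for $\sigma/4$. Fix $L_0$, and suppose that the conclusion fails with $L=j$ for triples $(Y_j,\alpha_j,\zeta_j)$. After passing to a subsequence, we may assume that:

- $\zeta_j\to\zeta$;
- the closed balls of radius $10$ about $\alpha_j(0)$ converge in the Hausdorff sense inside one compact metric space;
- the maps $\alpha_j$ converge on a finite $\varepsilon$-net of $(\overline{\mathbb B}(0,2),d_T)$.

For large $l$ and all $j\ge l$, the maps $\alpha_l$ and $\alpha_j$ then differ by at most $5\varepsilon$ on $\mathbb B(0,2)$, and
$$\mathbb B(\zeta_j,1/10)\subset\mathbb B(\zeta,1/9)\subset\mathbb B(\zeta_j,1/8).$$
Let $\beta_j$ be a nearest-point map from the ball in $Y_l$ to the ball in $Y_j$. Fix $l$ so large that each $\beta_j$ moves points by at most $\varepsilon$, and has the small distortion required by Proposition 2.5 for $L_0$ and $\sigma/4$.

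Let $\psi$ be the map given by Lemma 3.5 for $\alpha_l$, and put $K=\psi(\mathbb B(\zeta,1/9))$. On $\mathbb B(\zeta,1/9)$ we have
$$d(\psi,\alpha_l)\le\sigma/4,\qquad d(\beta_j\psi,\alpha_j)\le\sigma/4+6\varepsilon<3\sigma/4 .$$
So the required charts exist at all points of $K$ and of $\beta_j(K)$. Proposition 2.5 gives $L_1$-embeddings $\Phi_j$ near $K$ within $\sigma/4$ of $\beta_j$. The maps $\Phi_j\psi$ are within $\sigma$ of $\alpha_j$, and their constants do not depend on $j$. This is a contradiction. ∎

### 3.3 One marking for all scales

Consider now a sequence of manifolds with
$$(M_i,p_i)\to(T,0),\qquad\sec M_i\ge-\kappa_i^2,\qquad\kappa_i\to0.\tag{3.1}$$
Let $\theta=\Theta(0,r)$ be the *density* of $T$. It does not depend on $r$.

For $w,w'\in T$, put $\langle w,w'\rangle=\frac12\big(|w|^2+|w'|^2-d_T(w,w')^2\big)$. Choose a dense sequence $\xi_1,\xi_2,\dots$ in the unit sphere of $T$ that begins with the standard basis of $S$. Define
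$$F:T\to\ell^2,\qquad F(w)=\big(2^{-j}\langle w,\xi_j\rangle\big)_{j\ge1}.$$
This map is continuous and positively homogeneous. It is injective, because $F(w)=F(w')$ implies $|w|^2=\langle w,w'\rangle=|w'|^2$. The product structure of $T$ gives
$$F(w+y)=F(w)+F(y)\qquad(y\in S).\tag{3.2}$$

Choose $R_i\to\infty$ so slowly that $\kappa_iR_i\to0$ and $(R_i^{-1}M_i,p_i)\to(T,0)$. Choose points $a_i^j\in M_i$ that tend to $\xi_j$ under this second convergence. The *marking* of $M_i$ consists of the maps
$$b_i^j=d(a_i^j,p_i)-d(a_i^j,\cdot),\qquad F_i=(2^{-j}b_i^j)_{j\ge1},\qquad\pi_i=(b_i^1,\dots,b_i^k):M_i\to S .$$
Note that $F_i$ is $1$-Lipschitz and $\pi_i(p_i)=0$.

**Lemma 3.7.** Let $x_i\in B(p_i,1)$ and $0<t_i\le2$, with $\limsup\Theta(x_i,t_i)\le\theta$. Along a subsequence, $(t_i^{-1}M_i,x_i)$ converges to a space $(Y,x)$, and $(F_i-F_i(x_i))/t_i$ converges locally uniformly to a map $G$. There is an isometry $J$ of $T$ onto $Y$ with $J(0)=x$ and $G\circ J=F$.

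*Proof.* Since $\Theta(x_i,R_i)\to\theta$, Bishop–Gromov gives $\liminf\Theta(x_i,st_i)\ge\theta$ for all $s>0$. So a subsequence has a noncollapsed limit $(Y,x)$, which is nonnegatively curved. The limit $G$ exists by Arzelà–Ascoli, thanks to the weights $2^{-j}$.

In $Y$ we have $\Theta(x,s)=\theta$ for $s\ge1$. Concavity of the volume in $s^n$ extends this to all $s>0$. In particular $\Sigma_xY$ and $\Sigma_0T$ have the same volume.

Along a further subsequence, minimizing geodesics from $x_i$ to $a_i^j$ converge to rays $\gamma_j$ from $x$, with directions $\xi'_j$. The comparison angles $\tilde\angle\,a_i^jx_ia_i^l$ tend to $\angle(\xi_j,\xi_l)$. Monotonicity of comparison angles therefore gives
$$\angle(\xi_j',\xi_l')\ \ge\ \tilde\angle\,\gamma_j(s)\,x\,\gamma_l(s')\ \ge\ \angle(\xi_j,\xi_l)\qquad(s,s'>0).\tag{3.3}$$

Hence $\xi_j'\mapsto\xi_j$ extends to a $1$-Lipschitz map of a closed subset of $\Sigma_xY$ onto $\Sigma_0T$. That subset has full volume, so it is all of $\Sigma_xY$. By Theorems 3.2(a) and 3.3, the map is an isometry. Thus equality holds in (3.3), and $s\xi_j\mapsto\gamma_j(s)$ extends to an isometric embedding $J:T\to Y$. Its image is closed and has full volume in each ball about $x$, so $J$ is onto.

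Write $G=(2^{-j}G^j)$. The function $G^j$ is $1$-Lipschitz and satisfies $G^j(\gamma_j(s))=s$. Therefore
$$G^j(Jw)\ge\lim_{s\to\infty}\big(s-d_T(w,s\xi_j)\big)=\langle w,\xi_j\rangle .$$
For the reverse inequality, let $q_i$ be the point at distance $st_i$ from $x_i$ on the geodesic to $a_i^l$. Monotonicity gives $\liminf\tilde\angle\,a_i^jx_iq_i\ge\angle(\xi_j,\xi_l)$. The law of cosines then gives $G^j(\gamma_l(s))\le s\cos\angle(\xi_j,\xi_l)$. Since the points $s\xi_l$ are dense, $G\circ J=F$. ∎

**Definition 3.8.** Given $\eta>0$, a pair $(x,t)\in B(p_i,1)\times(0,2]$ is *thin* if $\Theta(x,r)\le\theta+\eta$ for some $r\in(0,t]$.

**Proposition 3.9.** For each $\varepsilon>0$, the following holds for all sufficiently small $\eta$ and all sufficiently large $i$.

(a) For each thin pair $(x,t)$ there is an $\varepsilon$-approximation $\alpha_{x,t}$ into $t^{-1}M_i$ with $\alpha_{x,t}(0)=x$ and
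$$\|F_i(\alpha_{x,t}(w))-F_i(x)-tF(w)\|\le\varepsilon t\qquad(|w|\le1/\varepsilon).$$

(b) Let $(x,t)$ and $(x',t')$ be thin. Put $y=\pi_i(x)$, $y'=\pi_i(x')$ and $s=\max\{t,t',d(x,x')\}$. Then
$$\big|d(x,x')-|y-y'|\big|\le\varepsilon s,\qquad\|F_i(x')-F_i(x)-F(y'-y)\|\le\varepsilon s .$$

*Proof.* Consider a sequence of counterexamples with $\eta\to0$ and $i\to\infty$. By Bishop–Gromov, thin pairs along this sequence satisfy the hypothesis of Lemma 3.7. Composing $J$ with the Gromov–Hausdorff approximations shows that (a) cannot fail.

For (b), note that $(x,s)$ and $(x',s)$ are thin. Apply the lemma to both, in one limit $Y$ of the spaces $s^{-1}M_i$, and keep the names $x,x'$ for the limit points. With $G$ normalized at $x$, we obtain isometries $J,J':T\to Y$ with
$$GJ=F,\qquad GJ'=F+G(x').$$
Write $x'=J(w)$ and $x=J'(w')$. Then $F(w)+F(w')=0$, so $\langle w,\cdot\rangle=-\langle w',\cdot\rangle$. This gives $|w|^2=|w'|^2=-\langle w,w'\rangle$.

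Hence either $w=0$, or $w$ lies on a line of $T$ through $0$. Since $C$ has no lines, $w\in S$. The first $k$ coordinates of $G(x')=F(w)$ now show that $(y'-y)/s\to w$. Both left-hand sides in (b), divided by $s$, therefore tend to zero. ∎

The points $a_i^j$ do not depend on $x$ or $t$. For this reason the errors do not accumulate from one scale to the next, however many scales there are.

## 4. Estimates

We argue by downward induction on the volume ratio.

**Definition 4.1.** For $\theta>0$, let $P(\theta)$ be the following statement. There is $L$ such that, whenever $M^n$ has $\sec\ge-1/L$ and $\Theta(q,1)\ge\theta$, the ball $B(q,1/L)$ has an $L$-chart.

By scaling, $P(\theta)$ also gives an $L$-chart on $B(q,r/L)$ whenever $\sec\ge-1/L$, $r\le1$ and $\Theta(q,r)\ge\theta$.

### 4.1 Preliminary estimates

Assume (3.1), with density $\theta<1$. We choose parameters in this order: a small $\sigma>0$; then $\varepsilon$ from Proposition 3.6; then $\eta<1-\theta$ from Proposition 3.9; and finally $i$ large.

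**Notation.** In Sections 4.1 and 4.2, $o(t)$ denotes a quantity bounded by $\omega(\sigma)t$, for a modulus $\omega$ that depends only on $T$, its coordinates and the $\xi_j$. In particular, $\omega$ is independent of $i$ and of all bi-Lipschitz constants.

Let $y\in S$ and $w,w'\in\overline{\mathbb B}(y,10t)$. After translation and rescaling, this ball is a fixed compact set. Hence each of the three numbers
$$|w-w'|/t,\qquad d_T(w,w')/t,\qquad\|F(w-y)-F(w'-y)\|/t\tag{4.1}$$
is bounded by a fixed modulus of any other.

To a thin pair $(x,t)$, with $y=\pi_i(x)$, we attach the map
$$A(w)=\alpha_{x,t}\big((w-y)/t\big)\in M_i .$$
It sends $y$ to $x$ and changes $d_T$-distances by at most $\varepsilon t$. The maps attached to different thin pairs nearly agree.

**Lemma 4.2.** Let $A,A'$ be attached to thin pairs $(x,t),(x',t')$ with $t'\le t$. Let $|w-y|\le2t$ and $|w'-y'|\le2t'$. Suppose that $|w-w'|\le t$ or that $d(A(w),A'(w'))\le t$. Then $|w'-y|\le9t$ and
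$$d(A(w'),A'(w'))=o(t).$$
If moreover $d(A(w),A'(w'))=o(t)$, then $|w-w'|=o(t)$.

*Proof.* In the first case $|y-y'|\le5t$, and in the second $d(x,x')\le(5+2\varepsilon)t$. In both cases Proposition 3.9(b) gives $d(x,x')\le6t$ and $|y-y'|\le7t$. So $|w'-y|\le9t$.

The point $q=A'(w')$ is within $9t$ of $x$. Hence it is within $\varepsilon t$ of some $A(w'')$ with $|w''-y|\le10t$. We compute $F_i(q)-F_i(x)$ in two ways using Proposition 3.9. Up to errors $O(\varepsilon t)$, it equals $F(w''-y)$, and it also equals
$$F(y'-y)+F(w'-y')=F(w'-y),$$
where we used (3.2). By (4.1), $d_T(w',w'')=o(t)$, which proves the estimate. Under the last hypothesis it follows that $d(A(w),A(w'))=o(t)$, and we apply (4.1) again. ∎

### 4.2 The distortion estimate near a cone

**Proposition 4.3.** Assume (3.1), with density $\theta<1$. Suppose that $P(\theta')$ holds for all $\theta'>\theta$. Then there is $L$ such that $B(p_i,1/L)$ has an $L$-chart for all large $i$.

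*Proof.* **Step 1: a Whitney cover.** On $\mathbb R^n$ define
$$\rho(z)=\inf\{\,|z-\pi_i(x)|+t:\ (x,t)\text{ thin}\,\}.$$
This function is $1$-Lipschitz. It has a positive lower bound, depending on $i$, because $M_i$ is smooth and $\theta+\eta<1$. Since $\Theta(p_i,r)\to\theta$ for each $r$, there are thin pairs $(p_i,s_i)$ with $s_i\to0$. Thus $\rho(z)\le|z|+s_i$, and $\rho\le1/50$ on $\Omega=\overline{\mathbb B}(0,1/100)$ for large $i$.

By Vitali's lemma, $\Omega$ is covered by finitely many balls
$$B_a=\mathbb B(z_a,r_a),\qquad z_a\in\Omega,\qquad r_a=\rho(z_a)/100,$$
such that the balls $\frac15B_a$ are disjoint. Neighbouring radii differ by a factor less than $2$, and each ball has at most $N(n)$ neighbours.

Put $t_a=2\rho(z_a)=200r_a\le1/25$. By the definition of $\rho$, there is a thin pair $(x_a,t_a)$ such that $y_a=\pi_i(x_a)$ satisfies $|z_a-y_a|\le t_a$. Let $A_a$ be the attached map. Since $|y_a|\le1/20$, comparing with $(p_i,s_i)$ in Proposition 3.9(b) gives $d(x_a,p_i)\le1/10$.

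**Step 2: local embeddings.** Let $q$ be within $2\sigma t_a$ of $A_a(u)$, where $u\in25B_a$. Then $q\in B(p_i,1)$. We claim that
$$\Theta(q,r_a)>\theta+\eta.\tag{4.2}$$
Otherwise $(q,r_a)$ is thin, and its attached map sends $y'=\pi_i(q)$ to $q$. Lemma 4.2, with $w=u$ and $w'=y'$, gives $|u-y'|=o(t_a)$. Then
$$100r_a=\rho(z_a)\le|z_a-y'|+r_a\le26r_a+o(r_a),$$
which is false for small $\sigma$.

By (4.2) and $P(\theta+\eta)$, for large $i$ the ball $B(q,t_a/L_0)$ has an $L_0$-chart, where $L_0$ depends on $\eta$ but not on $i$ or $a$. We may therefore apply Proposition 3.6 in $t_a^{-1}M_i$, with $\zeta=(z_a-y_a)/t_a$. Undoing the rescaling in both the domain and the target, we obtain $L_2$-embeddings
$$\phi_a:20B_a\to M_i,\qquad d(\phi_a,A_a)\le\sigma t_a .$$
The constant $L_2$ does not depend on $i$ or $a$.

**Step 3: gluing.** Let $a,b$ be neighbours, and let $u\in3B_a\subset15B_b$. Lemma 4.2, with $w=w'=u$, gives $d(\phi_a(u),\phi_b(u))=o(t_b)$.

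The map $\phi_b$ changes $d_T$-distances by $o(t_b)$. By (4.1), for small $\sigma$ it sends $\partial\mathbb B(u,r_b)$ to a set at distance at least $ct_b$ from $\phi_b(u)$, with $c>0$ independent of $\sigma$. Apply Lemma 2.3 to a minimizing geodesic from $\phi_b(u)$ to $\phi_a(u)$. It shows that $\phi_a(u)=\phi_b(u')$ for some $u'\in\mathbb B(u,r_b)$. By (4.1) again, $|u-u'|=o(r_b)$.

Thus (2.1) holds with $\delta=o(1)$. The threshold and the modulus in Lemma 2.4 do not depend on $L_2$, so the lemma applies for small $\sigma$. It gives an open map $\Phi$ on $\bigcup B_a\supset\Omega$ that is locally $L'$-bi-Lipschitz, with $L'$ independent of $i$. This map is injective on the part of its domain in each $3B_a$, and
$$d(\Phi,A_a)=o(t_a)\quad\text{on }B_a .$$

**Step 4: the chart.** Suppose that $\Phi(u)=\Phi(u')$, with $u\in B_a$, $u'\in B_b$ and $t_b\le t_a$. Then $d(A_a(u),A_b(u'))=o(t_a)$, and Lemma 4.2 gives $|u-u'|=o(t_a)$. For small $\sigma$ both points lie in $3B_a$, so $u=u'$.

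We now fix $\sigma$ small enough for all of the above. Then $\Phi$ is an $L'$-embedding. By Lemma 2.3, $\Phi(\Omega)$ contains the ball of radius $1/(100L')$ about $\Phi(0)$. Minimizing geodesics between points of the concentric ball of half the radius stay in $\Phi(\Omega)$, and $\Omega$ is convex. So $\Phi^{-1}$ is an $L'$-chart on this smaller ball.

Finally, choose $a$ with $0\in B_a$. Then $t_a\le3\rho(0)\le3s_i$, $|y_a|\le2t_a$ and $d(\Phi(0),x_a)\le3t_a$. Proposition 3.9(b) gives $d(x_a,p_i)\to0$. Hence $d(\Phi(0),p_i)\to0$ as $i\to\infty$, and the proposition holds with $L=400L'$. ∎

### 4.3 Proofs of the main results

*Proof of Theorem 1.2.* By Bishop–Gromov and rescaling, it suffices to prove $P(\theta)$ for all $\theta>0$. Note that $P(\theta)$ implies $P(\theta')$ for $\theta'>\theta$.

The statement holds for $\theta$ close to $1$. Indeed, if the lower curvature bound is close to $0$, the ball $B(q,1)$ is then Gromov–Hausdorff close to a Euclidean ball. So $q$ has an $n$-strainer of definite length, and distance coordinates give a $2$-chart on a ball of definite radius [BGP92, §9].

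Let $\theta_*<1$ be the infimum of the $\theta$ for which $P(\theta)$ holds, and suppose that $\theta_*>0$. For each large $i$ there is then a pointed manifold $(M_i,p_i)$ with
$$\sec\ge-1/i,\qquad\Theta(p_i,1)\ge\theta_*-1/i,$$
such that $B(p_i,1/i)$ has no $i$-chart. A subsequence converges to a nonnegatively curved limit space $(X,p)$. Its tangent cone $T$ at $p$ has density $\theta\ge\theta_*$.

Multiply the distances in $M_i$ by factors that tend to infinity sufficiently slowly. Then (3.1) holds, and there are still balls about $p_i$, with radii tending to $0$, that have no $i$-chart. If $\theta>\theta_*$, this contradicts $P((\theta+\theta_*)/2)$. If $\theta=\theta_*$, it contradicts Proposition 4.3. Hence $\theta_*=0$. ∎

*Proof of Theorem 1.3.* By Arzelà–Ascoli, the charts of Theorem 1.2 converge along subsequences to bi-Lipschitz maps on balls of the limit spaces. These maps are open, because the inclusion in Lemma 2.3 passes to the limit. So there is $L_0(n,v)$ such that every ball of radius $1/L_0$ in a space of $\overline{\mathcal M}(n,v)$ has an $L_0$-chart.

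Let $\alpha:X\to Y$ be an $\varepsilon$-isometry. Proposition 2.5, with $K=X$, gives an $L_1$-embedding $\Phi:X\to Y$ within $\sigma$ of $\alpha$. It is proper and open, and $Y$ is connected, so it is onto. A locally $L_1$-bi-Lipschitz homeomorphism between geodesic spaces is $L_1$-bi-Lipschitz. ∎

*Proof of Theorem 1.4.* By Gromov's compactness theorem, finitely many closed manifolds in $\mathcal M(n,v)$ approximate all the spaces in question to any prescribed accuracy. Part (a) therefore follows from Theorem 1.3.

For (b), fix a smooth triangulation of each model. The model is bi-Lipschitz to the corresponding complex of unit equilateral simplices. Take the $m$-fold edgewise subdivision [EG00], with $m=\lceil1/h\rceil$. Its simplices are copies, scaled by $1/m$, of finitely many shapes that depend only on $n$. Replacing each of them by an equilateral simplex of edge length $h$ changes the metric by a factor bounded in terms of $n$. ∎

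*Proof of Corollary 1.5.* Theorem 1.2, applied to $R^{-1}M$, gives an $L$-chart on $B(p,R/L)$ for every $R$. Normalize these charts to send $p$ to $0$. As $R\to\infty$, a subsequence converges to an $L$-bi-Lipschitz map $M\to\mathbb R^n$. Its image is closed by completeness and open by invariance of domain. ∎

## 5. Appendix

It remains to prove Lemma 3.5 for $n=4$, where Theorem 2.2 is not available. We apply that theorem to a three-dimensional distance sphere and extend radially. Let $Y_j\to T$ be as in the lemma.

### 5.1 A centre without critical points

**Lemma 5.1.** There are points $q_j\in Y_j$ converging to $0$, and numbers $\delta_j\to0$, such that for large $j$ the set $B(q_j,4)\setminus\{q_j\}$ carries a smooth vector field $V_j$ with $|V_j|\le1$ and the following properties.

- The function $f_j=d(q_j,\cdot)$ increases along $V_j$ at a locally uniformly positive rate.
- That rate is at least $1-\delta_j$ where $f_j\ge\delta_j$.
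- $V_j=\nabla f_j$ near $q_j$.

*Proof.* Take the strictly concave functions $u_j$ of Theorem 3.2(b) at the vertex of $T$. Let $q_j$ maximize $u_j$ on a closed ball of small fixed radius. Then $q_j\to0$.

Let $x\ne q_j$ lie in a smaller ball of fixed radius about $q_j$. By strict concavity, $u_j$ has positive derivative at $x$ along every minimizing geodesic to $q_j$. The directional derivative of $u_j$ at $x$ is concave and positively homogeneous. It is therefore positive on the convex hull of the initial vectors of these geodesics, and this hull does not contain $0$. So some unit vector makes an obtuse angle with all of them.

Now fix $\delta>0$, and let $\delta\le f_j(x)\le4$. Since $T$ is a cone, there is a point $x^+$ such that $\tilde\angle\,q_jxx^+$ tends to $\pi$ as $j\to\infty$, uniformly in $x$. By Toponogov's theorem, a direction from $x$ to $x^+$ makes an angle close to $\pi$ with every minimizing geodesic to $q_j$.

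These angle conditions persist in a neighbourhood of $x$ when the chosen vector is extended smoothly. As in [GS77], a partition of unity and the first variation formula give $V_j$. We let $\delta$ tend to zero slowly with $j$. ∎

### 5.2 Radial extension

*Proof of Lemma 3.5 for $n=4$.* In flow-box coordinates for $V_j$, the level sets of $f_j$ are Lipschitz graphs. So $Z_j=\{f_j=1\}$ is a closed Lipschitz $3$-manifold. Parametrizing the flow lines by $f_j$ gives a locally bi-Lipschitz homeomorphism
$$\Psi_j:Z_j\times(0,3)\to B(q_j,3)\setminus\{q_j\},\qquad f_j(\Psi_j(z,s))=s,\qquad\Psi_j(z,1)=z .$$
For small $s$ it has the form $\Psi_j(z,s)=\exp_{q_j}(s\,e_j(z))$, where $e_j$ is a bi-Lipschitz homeomorphism of $Z_j$ onto the unit tangent sphere.

The distance from the vertex of $T$ has no critical points on the unit sphere, which is $S^3$ in our coordinates. Theorem 3.1 gives homeomorphisms $g_j:S^3\to Z_j$ that converge to the identity. By Theorem 2.2 in dimension three, we may take them to be bi-Lipschitz for the round metric. Define
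$$\psi_j(0)=q_j,\qquad\psi_j(s\xi)=\Psi_j(g_j(\xi),s)\qquad(\xi\in S^3,\ 0<s<3).$$
This is a homeomorphism of $\mathbb B(0,3)$ onto $B(q_j,3)$, and it is locally bi-Lipschitz away from $0$. Near $0$ it is the exponential map composed with the cone over a bi-Lipschitz map of spheres, so it is bi-Lipschitz there as well. Hence it is an $L$-embedding on $\mathbb B(0,2)$ for some $L$.

For $s\ge\delta_j$, the curves $s\mapsto\psi_j(s\xi)$ are $(1-\delta_j)^{-1}$-Lipschitz. Any limit of such curves is a $1$-Lipschitz curve $c$ in $(T,d_T)$ with $|c(s)|=s$, and is therefore radial. Since $g_j$ converges to the identity, $\psi_j$ converges uniformly to the identity on $\mathbb B(0,2)$. This proves the lemma. ∎
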